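\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The uniformly bounded dual of general linear groups]{Explicit Hilbert spaces for the uniformly bounded dual of general linear groups and applications}
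\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible admissible representations of $\GL(n,\R)$ and $\GL(n,\C)$ that can be realized by uniformly bounded operators on a Hilbert space. They are the products of twisted Speh representations whose exponents lie in $(-\frac12,\frac12)$ and satisfy one linear relation for each length of Speh representation. The Hilbert norm is unique up to equivalence, and we construct the representations on explicit $L^2$-spaces.\\
As applications, we find the exact range in which the analytic continuation of the principal series, begun by Kunze and Stein, is uniformly bounded, and we show that uniformly bounded representations obey the same decay estimates as unitary ones.
\end{abstract}

\maketitle

\section*{Introduction}

A Hilbert space representation $\pi$ of a locally compact group is \emph{uniformly bounded} if $\sup_g\|\pi(g)\|<\infty$. For an amenable group such a representation is unitary in an equivalent inner product. Ehrenpreis--Mautner \cite{EM} discovered that this fails for $\SL(2,\R)$, and Kunze--Stein \cite{KS1,KS2} made the non-unitary examples a tool of harmonic analysis by continuing the principal series of $\SL(2,\R)$ and $\SL(n,\C)$ analytically. Their work raises the problem of finding the \emph{uniformly bounded dual} of a reductive group, that is, all irreducible admissible representations with a uniformly bounded realization. This paper solves it for $\GL(n,\R)$ and $\GL(n,\C)$, whose unitary duals are due to Vogan \cite{Vogan} (see also Tadi\'c \cite{Tadic}).

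In real rank one, the spherical principal series is uniformly bounded throughout the strip in which its matrix coefficients decay (see \cite{Cowling,ACD}). In higher rank decay is not enough, as one sees from Lafforgue's strong property (T) \cite{Lafforgue}. Families of examples are known, notably those of \cite{KS2,Stein}, but to our knowledge the uniformly bounded dual has not been determined for any simple Lie group of real rank at least two. The methods developed for the unitary dual start from an invariant Hermitian form. A uniformly bounded representation need not have one, and there is no preferred candidate for its norm.

Our starting point is the work of Arends--Bang-Jensen--Frahm \cite{ABF} on the unitary dual of $\mathrm{SO}_0(n+1,1)$. After a Fourier transform on the unipotent radical, a parabolic subgroup acts on their Hilbert spaces by induced representations which do not depend on the continuous parameter, and the intertwining operators become multipliers built from gamma functions. We show that for general linear groups a model of this kind is forced on every irreducible uniformly bounded representation, and we use gamma multipliers to construct all of them.

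\subsection*{The classification}

Let $F$ be $\R$ or $\C$ with its normalized absolute value, $G_n=\GL(n,F)$ and $\nu=|\det|$, and write $\times$ for normalized parabolic induction. Let $\delta$ be an irreducible unitary representation of $G_d$ which is square integrable modulo the center, so that $d=1$, or $d=2$ and $F=\R$. The \emph{Speh representation} $u(\delta,k)$ of $G_{dk}$ is the Langlands quotient of $\delta\nu^{(k-1)/2}\times\cdots\times\delta\nu^{-(k-1)/2}$. For $d=1$ it is the character $\delta\circ\det$.

\begin{thmalph}[see Theorems~\ref{thm:necessary} and~\ref{thm:sufficient}]\label{thm:A}
An irreducible admissible representation of $G_n$ has a uniformly bounded Hilbert space realization if and only if it is of the form
\begin{equation}\label{eq:product}
u(\delta_1,k_1)\nu^{s_1}\times\cdots\times u(\delta_q,k_q)\nu^{s_q}
\end{equation}
with real exponents $s_i$ such that
\begin{equation}\label{eq:conditions}
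|s_i|<\tfrac12\quad\text{for all }i,\qquad\qquad\sum_{i:\,k_i=k}d_is_i=0\quad\text{for all }k\geq1.
\end{equation}
Every such product is irreducible and determines the multiset of triples $(\delta_i,k_i,s_i)$.
\end{thmalph}

The unitary dual is the part where this multiset is invariant under $s\mapsto-s$.

\subsection*{Explicit Hilbert spaces}

The representations in Theorem~\ref{thm:A} are induced from those in which all $k_i$ are equal to one number $k$. In that case write $n=mk$ and suppose $m\geq2$. Let $P=G_{n-k}\ltimes V$ be the group of matrices whose last $k$ rows are those of the identity, and let $\overline V$ be the transpose of $V$. The groups $P$ and $\overline V$ generate $G_n$. Let $\cK_m$ be the unitary representation of $P$ induced from the character $\psi(\sum_i\tr x_{i,i+1})$ of the block unitriangular group of type $(k,\dots,k)$. Its restriction to $G_{n-k}$ is tempered, so functions of a tempered representation $\rho$ of $G_{n-k}$ act on it as spectral multipliers.

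\begin{thmalph}[see Theorem~\ref{thm:sufficient}]
If \eqref{eq:conditions} holds and all $k_i$ equal $k$, then \eqref{eq:product} is realized uniformly boundedly on the space of $\cK_m$, with $P$ acting by $\cK_m$. If the $\delta_i$ are characters, as always for $F=\C$, then $\overline v\in\overline V$ acts by $\Gamma^{-1}S(\overline v)\Gamma$. Here $S$ is a unitary representation of $\overline V$ independent of the $\delta_i$ and $s_i$, and $\Gamma$ is the multiplier
$$\rho\mapsto\prod_i\gamma(\tfrac12+s_i,\delta_i\otimes\rho^\vee,\psi).$$
\end{thmalph}

There are no other realizations, and several basic theorems on unitary representations of $G_n$ persist.

\begin{thmalph}[see Proposition~\ref{prop:unique} and Theorem~\ref{thm:structure}]
Let $\pi,\pi'$ be irreducible admissible uniformly bounded representations of general linear groups over $F$. The Hilbert norm of $\pi$ is determined up to equivalence by its Harish-Chandra module. The restriction of $\pi$ to the mirabolic subgroup is topologically irreducible, and $\pi\times\pi'$ is irreducible. If $\pi$ is Hermitian, then it is unitarizable.
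\end{thmalph}

\subsection*{Applications to principal series and matrix coefficients}

\begin{coralph}[see Corollary~\ref{cor:principal}]
An irreducible principal series $\chi_1\nu^{s_1}\times\cdots\times\chi_n\nu^{s_n}$, with $\chi_i$ unitary and $s_i$ real, has a uniformly bounded realization if and only if $\sum_is_i=0$ and $\max_i|s_i|<\frac12$.
\end{coralph}

For comparison, the tube of \cite{KS2} has base $\sum_i|s_i|<1$ in the hyperplane $\sum_is_i=0$, which is smaller when $n\geq4$. We also deduce the uniformly bounded dual of $\SL(n,F)$, and we show in Corollary~\ref{cor:decay} that uniform $L^p$-estimates for matrix coefficients pass from the unitary dual to the uniformly bounded dual.

\subsection*{Idea of the proof}

For the necessary conditions we renorm along solvable subgroups, which makes Mackey theory available on the mirabolic subgroup. This extends Sahi's adduced representation \cite{Sahi89}, the archimedean form of a construction of Bernstein \cite{Bernstein}, to the uniformly bounded setting. Baruch's theorem \cite{Baruch} shows that the adduced representation has scalar commutant. Without unitarity this does not imply irreducibility, and we close the gap by a self-duality argument in the style of Gelfand--Kazhdan. It follows that the product of $\pi$ with its Hermitian dual is unitary, and the known unitary dual then yields \eqref{eq:product}. The linear relations say that the successive adduced representations have unitary central characters.

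For the construction we follow Kunze--Stein in making a large subgroup act independently of the parameters. The Godement--Jacquet functional equation shows that each character factor contributes one gamma multiplier; for two factors this goes back to Stein \cite{Stein}. The relations in \eqref{eq:conditions} make the growth of these multipliers cancel. The remaining Speh factors over $\R$ are reached through ends of complementary series. Models such as $\cK_m$ were studied over $p$-adic fields by Lapid--Mao \cite{LM}.

\section{The unitary dual of general linear groups}

This section fixes notation and states the results on Speh representations and gamma factors that we use.

\subsection{Groups and representations}

Put $\psi(x)=e^{2\pi i\tr_{F/\R}x}$. Characters of $F^\times$ are regarded as characters of each $G_k$ through the determinant. Hilbert spaces are separable and representations are strongly continuous. Two uniformly bounded representations are isomorphic if there is a bounded invertible intertwiner.

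Let $\cU_n$ be the class of uniformly bounded representations of $G_n$ which are admissible of finite length. Thus $\cU_0$ consists of finite-dimensional spaces. We call an irreducible admissible representation \emph{uniformly boundable} if its Harish-Chandra module is that of a member of $\cU_n$. We freely use the basic theory of admissible representations and the Casselman--Wallach theorem \cite{Wallach}.

We write $\pi^\vee$ for the dual and $\pi^+$ for the Hermitian dual of $\pi$, and put $\pi^\sharp(g)=\pi^\vee((g^t)^{-1})$. Since $g$ is conjugate to $g^t$, an irreducible $\pi$ has the same character as $\pi^\sharp$.

Normalized induction of a uniformly bounded representation from a closed subgroup is defined as in the unitary case, the norm being computed with a Borel section. Another section gives an equivalent norm, and the result is uniformly bounded. The following rules are proved by changes of variables and therefore remain valid: induction in stages, compatibility with duals, the projection formula $\Ind(\rho\otimes\sigma)\simeq\rho\otimes\Ind\sigma$ for a representation $\rho$ of the larger group, and Mackey's formula for the restriction to a subgroup having an orbit with null complement.

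\subsection{Speh representations}

\begin{theorem}[\cite{Vogan,Tadic}]\label{thm:VT}
\begin{enumerate}
\item The irreducible unitary representations of the groups $G_n$ are exactly the products of representations $u(\delta,k)$ and $u(\delta,k)\nu^s\times u(\delta,k)\nu^{-s}$ with $0<s<\frac12$.
\item Under $\times$, the sum over $n$ of the Grothendieck groups of $G_n$ is a polynomial ring over $\mathbb Z$. The $u(\delta,k)\nu^s$, $s\in\R$, are pairwise distinct prime elements of it.
\end{enumerate}
\end{theorem}

For $F=\R$ and $l\geq1$, let $\delta_{(l)}$ be the discrete series of $G_2$ whose Langlands parameter is induced from the character $e^{i\theta}\mapsto e^{il\theta}$ of $\C^\times/\R_{>0}$. Every $\delta$ with $d=2$ equals $\delta_{(l)}\nu^t$ for some $t\in i\R$. For fixed $k$ put $u_l=u(\delta_{(l)},k)$. We also put $\delta_{(0)}=1\times\sgn$, and let $u_0$ be the product of the characters $1$ and $\sgn$ of $G_k$.

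\begin{proposition}[\cite{SahiStein} for (1) and (2), {\cite[\S13]{BR}} for (3)]\label{prop:Speh}
Let $l\geq1$.
\begin{enumerate}
\item $u_l$ is a quotient of a product of two characters of $G_k$ with absolute values $\nu^{\pm l/2}$. For $l=1$ these characters can be taken to be $\nu^{\pm1/2}$.
\item The restriction of $u_l$ to the group of matrices $\left(\begin{smallmatrix}a&v\\0&1_k\end{smallmatrix}\right)$ is induced from the character $\psi(\tr v)$ of the subgroup $a=1$.
\item $u_{l+1}\times u_{l-1}$ is a composition factor of $u_l\nu^{1/2}\times u_l\nu^{-1/2}$.
\end{enumerate}
\end{proposition}

\subsection{Gamma factors}

For an irreducible tempered representation $\rho$ of $G_r$ let
$$\gamma(\delta\nu^s)(\rho)=\gamma(\tfrac12+s,\delta\otimes\rho^\vee,\psi)$$
be the gamma factor of the tensor product of Langlands parameters. On a tempered unitary representation of $G_r$ this function of $\rho$ defines a spectral multiplier $\Gamma(\delta\nu^s)$. All these multipliers commute.

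\begin{lemma}\label{lem:gamma}
The functions $\gamma(\delta\nu^s)$ for $s\in i\R$, and $\gamma(\delta\nu^s)\gamma(\delta\nu^{-s})$ for $-\frac12<s<\frac12$, have modulus one. On the set where $|\Re s_i|<\frac12$ and $\sum_id_i\Re s_i=0$, the product $\prod_i\gamma(\delta_i\nu^{s_i})$ and its inverse are bounded in $\rho$, locally uniformly in $s$.
\end{lemma}

\begin{proof}
For an irreducible unitary parameter, the gamma factor at $\frac12+s$ has the form
$$c\,B^{s+it}\,\frac{\Gamma(a-\kappa(s+it))}{\Gamma(a+\kappa(s+it))},\qquad|c|=1,\quad t\in\R,\quad a\geq\frac\kappa2.$$
Here $(\kappa,B)=(\frac12,\pi)$ for a character of $\R^\times$, and $(\kappa,B)=(1,4\pi^2)$ otherwise. This gives the first claim. For $|\Re s|<\frac12$ there is no zero or pole, and by Stirling's formula the modulus is comparable to $(a+|t|)^{-2\kappa\Re s}$, locally uniformly in $s$.

Let $C(\varphi)$ be the product of the numbers $(a+|t|)^{2\kappa}$ over the irreducible summands of a parameter $\varphi$. Tensoring with a fixed $\delta$ changes $a$ and $t$ by bounded amounts and multiplies the dimension by $d$, so $C(\delta\otimes\rho^\vee)$ is comparable to $C(\rho^\vee)^d$. The product in question is thus comparable to $C(\rho^\vee)^{-\sum d_i\Re s_i}=1$.
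\end{proof}

The gamma factor of a discrete series equals that of any principal series containing it. For $F=\R$, $l\geq1$ and $t\in i\R$ this gives
\begin{equation}\label{eq:gammaends}
\begin{aligned}
\gamma(\nu^{t+1/2})\gamma(\nu^{t-1/2})&=\gamma(\delta_{(1)}\nu^t),\\
\gamma(\delta_{(l)}\nu^{t+1/2})\gamma(\delta_{(l)}\nu^{t-1/2})&=\gamma(\delta_{(l+1)}\nu^t)\gamma(\delta_{(l-1)}\nu^t),
\end{aligned}
\end{equation}
at all $\rho$ where no factor has a zero or pole.

On any space of matrices we use the unitary Fourier transform $\widehat\Phi(Y)=\int\Phi(X)\psi(\tr XY^t)\,dX$. Let $\Pi$ be a tempered unitary representation of $G_r$ and $\Phi$ a Schwartz function on $\Mat_{r\times r}$. The integral
\begin{equation}\label{eq:zeta}
Z_\Pi(\Phi,s)=\int_{G_r}\Phi(h)\nu(h)^{r/2+s}\Pi(h)^{-1}\,dh\qquad(\Re s>-\tfrac12)
\end{equation}
converges in operator norm as a limit of truncations, is holomorphic in $s$ and is continuous in $\Phi$. Indeed, by Herz's majorization principle, $\|\Pi(f)\|\leq\int f'\,\Xi$ whenever $|f|\leq f'$ and $f'$ is bi-invariant under the maximal compact subgroup. Here $\Xi$ is Harish-Chandra's function, whose zeta integral converges in the stated range. Applying the Godement--Jacquet functional equation \cite{GJ,Jacquet79} to each spectral component gives
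\begin{equation}\label{eq:GJ}
\int_{G_r}\widehat\Phi(h^t)\nu(h)^{r/2}\Pi(h)\,dh=\Gamma(1)\,Z_\Pi(\Phi,0),
\end{equation}
where $\Gamma(1)$ is the multiplier of the trivial character.

\section{Mirabolic subgroups and the Fourier transform}

We now adapt the Mackey theory of mirabolic subgroups to uniformly bounded representations.

\subsection{The product formula}

Fix a block size $b\geq1$. Let $P_n=G_{n-b}\ltimes V_n$ be the group of matrices in $G_n$ whose last $b$ rows are those of the identity, so that $V_n=\Mat_{(n-b)\times b}$. For $n\geq2b$ let $\psi_n$ be the character of $V_n$ obtained by applying $\psi\circ\tr$ to the last $b$ rows. Its $G_{n-b}$-orbit has null complement in $\widehat V_n$, and its stabilizer is $P_{n-b}$. For uniformly bounded representations $\tau$ of $G_{n-b}$ and $\sigma$ of $P_{n-b}$, let $E\tau$ be the extension of $\tau$ to $P_n$ which is trivial on $V_n$, and put
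$$I\sigma=\Ind_{P_{n-b}V_n}^{P_n}(\sigma\otimes\psi_n).$$
For $b=1$ and unitary representations the next lemma is due to Sahi \cite{Sahi89}.

\begin{lemma}\label{lem:product}
Let $\pi_1,\pi_2$ be uniformly bounded representations of $G_{n_1},G_{n_2}$ with $\pi_i|_{P_{n_i}}\simeq I^{a_i-1}E\tau_i$. Then
$$(\pi_1\times\pi_2)|_{P_{n_1+n_2}}\simeq I^{a_1+a_2-1}E(\tau_1\times\tau_2).$$
\end{lemma}

\begin{proof}
For representations $\sigma$ of $P_r$ and $\pi$ of $G_t$, define representations $\sigma\times\pi$ and $\pi\times\sigma$ of $P_{r+t}$ by inducing
$$\begin{pmatrix}a&x&v\\0&g&0\\0&0&1_b\end{pmatrix}\mapsto\sigma\begin{pmatrix}a&v\\0&1_b\end{pmatrix}\otimes\pi(g)\qquad\text{and}\qquad\begin{pmatrix}g&*\\0&p\end{pmatrix}\mapsto\pi(g)\otimes\sigma(p),$$
respectively. Call the first subgroup $Q$. The lemma follows from five isomorphisms:
\begin{gather*}
(\pi_1\times\pi_2)|_P\simeq(\pi_1|_P)\times\pi_2,\qquad\pi\times E\tau\simeq E(\pi\times\tau),\qquad\pi\times I\sigma\simeq I(\pi\times\sigma),\\
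E\tau\times\pi\simeq I(\tau\times\pi|_P)\quad(t\geq b),\qquad I\sigma\times\pi\simeq I(\sigma\times\pi).
\end{gather*}
The $n_1$-dimensional subspaces which project onto the last $b$ coordinates form a $P$-orbit with null complement in the Grassmannian, with stabilizer $Q$. This gives the first isomorphism. The next two are induction in stages.

For the fourth, induce first to $QV_{r+t}$. By the projection formula the result is $\tau\otimes\pi\otimes L^2(\Mat_{t\times b})$. The Fourier transform identifies the last factor with the representation induced from $\psi_{r+t}$ on the subgroup where $g\in P_t$. Now apply the projection formula and induction in stages.

For the fifth, let $J$ be the group of matrices
$$\begin{pmatrix}a&y&x_1&v_1\\0&1_b&x_2&v_2\\0&0&g&w\\0&0&0&1_b\end{pmatrix},$$
and let $J_1,J_2$ be the subgroups $w=0$ and $x_2=0$. Then $\rho=\sigma\left(\begin{smallmatrix}a&y\\0&1\end{smallmatrix}\right)\otimes\pi(g)$ is a representation of $J$, and $\psi(\tr v_2)$ is a character of each $J_i$. The representation $I\sigma\times\pi$ is induced from $\rho\otimes\psi(\tr v_2)$ on $J_1$. After exchanging the two middle blocks, $I(\sigma\times\pi)$ is induced from the same formula on $J_2$. The two representations $\Ind_{J_i}^J\psi(\tr v_2)$ are the Schr\"odinger models of the Heisenberg group in $(x_2,w,v_2)$, extended by the natural action of $g$, so the Fourier transform intertwines them. The projection formula finishes the proof.
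\end{proof}

\subsection{Decomposing the restriction}

From here to the end of Section~\ref{sec:necessary} we take $b=1$. We identify $\widehat V_n$ with row vectors $\xi$ by $v\mapsto\psi(\xi v)$, so that $\psi_n$ corresponds to $\xi_0=(0,\dots,0,1)$. Let $B_0\subset G_{n-1}$ be the solvable group of matrices which differ from the identity only in the last row. Taking the last row identifies $B_0$ with $X_0=\{\xi:\xi_{n-1}\neq0\}$. We write $g_\xi$ for the element with last row $\xi$.

\begin{proposition}\label{prop:Mackey}
Every uniformly bounded representation $(\pi,H)$ of $P_n$, $n\geq2$, is isomorphic to $EH'\oplus IH''$, with uniformly bounded representations $H'$ of $G_{n-1}$ and $H''$ of $P_{n-1}$. Every bounded intertwiner between two such representations has the form $T'\oplus IT''$, with bounded intertwiners $T'$ and $T''$.
\end{proposition}

\begin{proof}
Since $B_0V_n$ is amenable, we may assume that it acts unitarily. Let $\mathsf P$ be the spectral measure of $V_n$. For $g\in G_{n-1}$ and Borel sets $\Omega$ we have
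\begin{equation}\label{eq:covariance}
\mathsf P(\Omega)\pi(g)=\pi(g)\mathsf P(\Omega g),
\end{equation}
because bounded intertwiners of unitary representations of $V_n$ intertwine their spectral measures. Hence $H$ is the sum of the invariant subspaces $H'=\mathsf P(\{0\})H$ and $H_1=(H')^\perp$.

On $H_1$ the measure $\mathsf P$ is quasi-invariant under $G_{n-1}$, which is transitive on the non-zero vectors. It is therefore concentrated on $X_0$. By the imprimitivity theorem for the unitary representation of $B_0V_n$, we have $H_1=L^2(B_0;H'')$ for a Hilbert space $H''$. Here $B_0$ acts by right translation and $v$ acts by multiplication with $\psi(\xi v)$.

A smooth vector $f$ has as its $H_1$-component a smooth function on $B_0$. Let $e(f)\in H''$ be its value at the identity. The map $e:H^\infty\to H''$ is continuous with dense image. For $p\in P_{n-1}$, formula \eqref{eq:covariance} gives $\|\mathsf P(\Omega)\pi(p)f\|\leq C\|\mathsf P(\Omega p)f\|$, where $C=\sup_g\|\pi(g)\|$. Shrinking $\Omega$ to $\xi_0$ we obtain
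$$\|e(\pi(p)f)\|\leq C\,\nu(p)^{1/2}\|e(f)\|.$$
Thus $\sigma(p)e(f)=\nu(p)^{-1/2}e(\pi(p)f)$ defines a uniformly bounded representation $\sigma$ on $H''$. The map sending $f$ to $g\mapsto e(\pi(g)f)$ is then an isomorphism $H_1\to I\sigma$.

An intertwiner respects the spectral measures and commutes with translations by $B_0$. On $L^2(B_0)\otimes H''$ it is therefore of the form $1\otimes T''$, and applying $e$ shows that $T''$ intertwines the actions of $P_{n-1}$.
\end{proof}

By iteration we obtain uniformly bounded representations $H^{(j)}$ of $G_{n-j}$ with
\begin{equation}\label{eq:decomposition}
H\simeq\bigoplus_{j=1}^nI^{j-1}EH^{(j)}.
\end{equation}
An intertwiner $T$ is injective, has dense range, or is invertible if and only if the same holds for all its components $T^{(j)}$. The construction commutes with Hermitian duals. It also commutes with duals, since conjugation by a diagonal sign matrix in $P_n$ centralizing $G_{n-j}$ converts $\overline\psi$ to $\psi$.

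\subsection{Smooth vectors}

For a smooth Fr\'echet representation $W$ of $P_n$ of moderate growth, let $DW$ be the Hausdorff space of $(V_n,\psi_n)$-coinvariants, twisted by $\nu^{-1/2}$. It is a representation of $P_{n-1}$ of the same kind.

\begin{lemma}\label{lem:smooth}
Let $H$ be uniformly bounded and $W\to H$ a continuous injective $P_n$-map with dense image. Then $e$ induces an injective $P_{n-1}$-map $DW\to H''$ with dense image.
\end{lemma}

\begin{proof}
A vector of $H''$ orthogonal to $e(W)$ is orthogonal to all values on $B_0$ of all elements of $W$, and hence vanishes. This proves density.

Suppose $e(w)=0$. Choose $\phi\in C_c^\infty(X_0)$ with $\phi(\xi_0)=1$, and put
$$f(\xi)=\phi(\xi)\pi(g_\xi)^{-1}w,\qquad y=\int_{V_n}\pi(v)\Big(\int f(\xi)\psi(-\xi v)\,d\xi\Big)dv.$$
The inner integral is rapidly decreasing in $v$, so $y\in W$. If $\ell$ is a continuous linear map on $W$ transforming under $V_n$ by the character $\xi$, then $\ell(y)=\ell(f(\xi))$ by Fourier inversion. Taking for $\ell$ the projection to $H'$ and the maps $e\circ\pi(g_\xi)$ shows that $y$ vanishes in $H$, so $y=0$. Taking for $\ell$ the quotient map to $DW$ shows that $w$ and $y$ have the same class.
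\end{proof}

We also need two known computations.

\begin{theorem}[{\cite{AGS1,AGS2}, with \cite{Sahi89,Sahi90,SahiStein} for (2)}]\label{thm:AGS}
\begin{enumerate}
\item Let $\chi_i$ be arbitrary characters of $G_{n_i}$, $1\leq i\leq m$. Then $D^{m-1}(\chi_1\times\cdots\times\chi_m)^\infty$ is isomorphic, as a representation of $G_{n-m}$, to the smooth vectors of $\chi_1|_{G_{n_1-1}}\times\cdots\times\chi_m|_{G_{n_m-1}}$.
\item If \eqref{eq:product} is one of the unitary products of Theorem~\ref{thm:VT}, its restriction to $P_n$ is $I^{m-1}E\tau$, where $m=\sum_id_i$ and $\tau$ is obtained by replacing each $k_i$ by $k_i-1$.
\end{enumerate}
\end{theorem}

\section{Adduced representations and necessary conditions}\label{sec:necessary}

In this section we show that the decomposition \eqref{eq:decomposition} preserves finite length and irreducibility, and we deduce one half of Theorem~\ref{thm:A}.

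\subsection{Uniqueness of the Hilbert space}

Let $N_j$ be the upper unitriangular group in $G_j$, with character $\psi(\sum_ix_{i,i+1})$.

\begin{lemma}\label{lem:admissible}
If $H\in\cU_n$, then $H^{(j)}\in\cU_{n-j}$ for all $j$.
\end{lemma}

\begin{proof}
Evaluating $j-1$ times and then projecting gives a continuous map $H^\infty\to H^{(j)}$ with dense image. Up to a twist it is $G_{n-j}$-equivariant. It is invariant under the unipotent radical $U$ of the parabolic subgroup of type $(n-j,j)$, and it transforms by $\psi$ under $N_j$. In particular it factors through $W=H^\infty/\overline{\mathfrak uH^\infty}$.

The Jacquet module of the Harish-Chandra module of $H$ has finite length \cite[Chapter~4]{Wallach} and dense image in $W$. Hence $W$ is a Casselman--Wallach representation of $G_{n-j}\times G_j$. Take a composition series of $W$, and filter $H^{(j)}$ by the closures of the images of its terms. Each graded piece receives a map with dense image from an irreducible $\tau\widehat\otimes\sigma$. By uniqueness of Whittaker functionals on $\sigma$ \cite{Shalika}, this map factors through $\tau$. So each graded piece is zero or irreducible admissible.
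\end{proof}

\begin{proposition}\label{prop:unique}
For $H_1,H_2\in\cU_n$, every morphism of Harish-Chandra modules extends to a bounded intertwiner $H_1\to H_2$. In particular, a Harish-Chandra module has at most one uniformly bounded realization up to isomorphism.
\end{proposition}

\begin{proof}
A bounded injective intertwiner $T$ with dense range between members of $\cU_n$ is invertible. This is clear for $n=0$, and it follows by induction on applying Lemma~\ref{lem:admissible} to the components $T^{(j)}$.

Given a morphism, the closure of its graph in $H_1\oplus H_2$ belongs to $\cU_n$ and has the graph as its Harish-Chandra module. Its projection to $H_1$ is injective with dense range, hence invertible.
\end{proof}

\subsection{Irreducibility}

Baruch \cite{Baruch} proved that an eigendistribution on $G_n$ for the center of the enveloping algebra, if invariant under conjugation by $P_n$, is invariant under conjugation by $G_n$. The usual consequence does not require unitarity.

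\begin{lemma}\label{lem:Schur}
If $\pi\in\cU_n$ is irreducible, every bounded operator $T$ commuting with $\pi(P_n)$ is scalar.
\end{lemma}

\begin{proof}
Baruch's theorem applies to $f\mapsto\tr(T\pi(f))$. Thus $\pi(g)T\pi(g)^{-1}-T$ has zero trace against every $\pi(f)$. By irreducibility these operators include all rank one operators built from $K$-finite vectors, where $K$ is the maximal compact subgroup. Hence $T$ commutes with $G_n$ and is scalar.
\end{proof}

For irreducible $\pi\in\cU_n$, $n\geq1$, only one summand can therefore occur in \eqref{eq:decomposition}:
$$\pi|_{P_n}\simeq I^{m-1}E(A\pi),\qquad m=m(\pi),\quad A\pi\in\cU_{n-m}.$$
We call $A\pi$ the \emph{adduced representation}. By Lemma~\ref{lem:Schur} and Proposition~\ref{prop:unique}, its Harish-Chandra module has only scalar endomorphisms.

\begin{proposition}\label{prop:irreducible}
The representation $\tau=A\pi$ is irreducible.
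\end{proposition}

\begin{proof}
This is clear if $m=n$. Otherwise it suffices to prove $\tau\simeq\tau^\sharp$. Indeed, an irreducible quotient $\tau_1$ of $\tau$ then gives a non-zero endomorphism
$$\tau\twoheadrightarrow\tau_1\simeq\tau_1^\sharp\hookrightarrow\tau^\sharp\simeq\tau$$
of Harish-Chandra modules. It is scalar, so $\tau=\tau_1$.

For $1\leq j\leq m$ let $U_j$ be the group of matrices
$$\begin{pmatrix}1_{n-m}&X\\Y&z\end{pmatrix},\qquad z\in N_m,$$
where $X$ is supported in the columns of index $>j$ and $Y$ in the rows of index $<j$. This is the unipotent radical of a parabolic subgroup, and $\psi(\sum z_{i,i+1})$ is a character of it. Let $W_j(\pi)$ be the corresponding Hausdorff coinvariants of $\pi^\infty$, a representation of $G_{n-m}$. We write $\sim$ for isomorphism up to a real power of $\nu$.

We have $W_1(\pi)\sim D^{m-1}\pi^\infty$. By Lemma~\ref{lem:smooth} this injects densely into $\tau$, so the Casselman--Wallach theorem gives
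\begin{equation}\label{eq:smoothadduced}
D^{m-1}\pi^\infty\simeq\tau^\infty.
\end{equation}
In the same way $W_1(\pi^\vee)\sim(\tau^\vee)^\infty$. Let $w=\operatorname{diag}(1_{n-m},w_m)$ with $w_m$ antidiagonal with alternating entries $\pm1$. The automorphism $g\mapsto w(g^t)^{-1}w^{-1}$ exchanges $U_1$ and $U_m$, preserves their characters, and carries $\pi^\infty$ to $(\pi^\vee)^\infty$. On $G_{n-m}$ it is the inverse transpose. Hence $W_m(\pi)\sim(\tau^\sharp)^\infty$.

We compare $W_j$ with $W_{j+1}$ by root exchange (cf.\ \cite{GGS}). Take coinvariants under $U_j\cap U_{j+1}$ first. On the resulting space, column $j+1$ of $X$ and row $j$ of $Y$ give two vector groups, with elements $x$ and $y$, whose commutator acts by $\psi(yx)$. The spaces $W_j$ and $W_{j+1}$ are the coinvariants of these two groups.

Let $\ell$ be a continuous $x$-invariant linear map into a Fr\'echet space. Then $y\mapsto\ell(yf)$ is rapidly decreasing, because multiplication by a coordinate of $y$ amounts to differentiating $f$ along $x$. So $\ell'(f)=\int\ell(yf)\,dy$ is continuous and $y$-invariant. By Fourier inversion the same construction with $x$ and $y$ interchanged recovers $\ell$. This gives an isomorphism $W_j\simeq W_{j+1}$, which is $G_{n-m}$-equivariant up to the Jacobian of $dy$.

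Altogether $\tau^\infty\sim(\tau^\sharp)^\infty$. Both are uniformly bounded, so the center acts on each by a unitary character, and the power of $\nu$ is trivial.
\end{proof}

\begin{theorem}\label{thm:structure}
Let $\pi\in\cU_n$ and $\pi'\in\cU_{n'}$ be irreducible.
\begin{enumerate}
\item $\pi|_{P_n}$ is topologically irreducible.
\item $\pi\times\pi'$ is irreducible, $m(\pi\times\pi')=m(\pi)+m(\pi')$ and $A(\pi\times\pi')\simeq A\pi\times A\pi'$.
\item If $\pi\simeq\pi^+$, then $\pi$ is unitary in an equivalent inner product.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\tau$ is irreducible, then $I^{m-1}E\tau$ is topologically irreducible. To see this, let $T$ be the inclusion of a non-zero closed invariant subspace. Then $T^{(m)}$ is non-zero, so it has dense range, and hence so does $T$. Together with Proposition~\ref{prop:irreducible} this proves (1). With Lemma~\ref{lem:product} it proves (2), by induction on $n+n'$.

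We prove (3) by induction on $n$. We have $A\pi\simeq(A\pi)^+$, so we may assume that $A\pi$ is unitary. Then $P_n$ preserves an equivalent inner product $(\cdot,\cdot)$ on $\pi$. By Proposition~\ref{prop:unique} the $G_n$-invariant Hermitian form is bounded, so it equals $(T\cdot,\cdot)$ with $T$ bounded and commuting with $P_n$. By Lemma~\ref{lem:Schur} the operator $T$ is scalar.
\end{proof}

\subsection{The necessary conditions}

\begin{theorem}\label{thm:necessary}
Every irreducible $\pi\in\cU_n$ is infinitesimally equivalent to a product \eqref{eq:product} satisfying \eqref{eq:conditions}, for a unique multiset of triples $(\delta_i,k_i,s_i)$.
\end{theorem}

\begin{proof}
The representation $\pi\times\pi^+$ is irreducible and has the same character as its Hermitian dual $\pi^+\times\pi$. By Theorem~\ref{thm:structure} it is unitarizable. By Theorem~\ref{thm:VT}, its class in the Grothendieck ring is a product of primes $u(\delta,k)\nu^s$ with $|s|<\frac12$. Unique factorization shows that $\pi$ is the product of a uniquely determined part of them. This gives \eqref{eq:product} and the inequalities.

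Apply Theorem~\ref{thm:AGS}~(2) repeatedly to $\pi\times\pi^+$. By Theorem~\ref{thm:structure}~(2) and $A(\pi^+)\simeq(A\pi)^+$ we find
\begin{equation}\label{eq:depth}
m(A^j\pi)=\sum_{i:\,k_i>j}d_i.
\end{equation}
By Proposition~\ref{prop:Speh}~(1), $\pi^\infty$ is a quotient of a product $M_0$ of characters. The $i$-th factor of $\pi$ contributes $d_i$ characters of $G_{k_i}$, whose real exponents have sum $d_is_i$. Let $M_j$ be obtained by restricting these characters to $G_{k_i-j}$ and omitting those with $k_i\leq j$. The number of factors of $M_j$ is \eqref{eq:depth}. The functor $D$ preserves surjections, so \eqref{eq:smoothadduced} and Theorem~\ref{thm:AGS}~(1) show inductively that $(A^j\pi)^\infty$ is a quotient of $M_j$. Its central character is unitary, which means that
$$\sum_id_i\max(k_i-j,0)\,s_i=0\qquad(j\geq0).$$
The second difference of this identity at $j=k$ is the relation in \eqref{eq:conditions}.
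\end{proof}

\section{Gamma multipliers and explicit Hilbert spaces}

We now construct the representations. Fix $k\geq1$ and use block size $b=k$. For representations of $G_n$, $n=mk$, we write $r=n-k$, $P=P_n$ and $V=V_n$.

\subsection{A common Hilbert space}

Put $\cK_m=I^{m-1}E(\C)$. By Mackey theory this is an irreducible unitary representation of $P$, and it is the one described in the introduction. Its restriction to $G_r$ is induced from a character of a unipotent group and is therefore tempered. From now on the multipliers $\Gamma(\cdot)$ refer to this restriction.

By a \emph{$k$-product} we mean a product $\pi$ of unitary representations $u(\delta_i,k)$. By Proposition~\ref{prop:Speh}~(2) and Lemma~\ref{lem:product} we have $\pi|_P\simeq\cK_m$. Hence there is a unique unitary representation $R_\pi\simeq\pi$ on the space of $\cK_m$ which extends $\cK_m$. It does not depend on the order of the factors. For $m\geq2$ we put
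\begin{equation}\label{eq:defS}
\Gamma(\pi)=\prod_i\Gamma(\delta_i),\qquad S_\pi(\overline v)=\Gamma(\pi)R_\pi(\overline v)\Gamma(\pi)^{-1}\qquad(\overline v\in\overline V).
\end{equation}
We write $\one$ for the trivial character of $G_k$ and $\one^j$ for its $j$-fold product.

\subsection{Adding a character}

The proof of the next proposition uses Godement sections, as in \cite{Jacquet09}.

\begin{proposition}\label{prop:character}
If $\pi$ is a non-empty $k$-product and $\chi$ is a unitary character of $G_k$, then $S_{\pi\times\chi}$ does not depend on $\chi$.
\end{proposition}

\begin{proof}
For a unitary representation $(\sigma,H)$ of $G_r$, realize $\sigma\times\one$ on functions $f$ on $\Mat_{r\times n}$ with
$$f(hX)=\nu(h)^{-n/2}\sigma(h)f(X)\qquad(h\in G_r),$$
on which $g$ acts by $\nu(g)^{r/2}f(Xg)$. Restriction to $X=(1_r,x)$ gives a unitary representation $J_\sigma$ on $L^2(\Mat_{r\times k};H)$. Here $V$ acts by translations, and $G_r$ acts by
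$$\Pi_\sigma(h)\phi(x)=\nu(h)^{-k/2}\sigma(h)\phi(h^{-1}x).$$
Take $\sigma=\pi\chi^{-1}$, so that $\pi\times\chi\simeq J_\sigma\otimes\chi$. The restriction of $J_\sigma\otimes\chi$ to $P$ is independent of $\chi$, and we identify it with $\cK_m$ by one fixed unitary operator. In particular $\Pi_\sigma=\Pi_\pi\chi^{-1}$ is tempered, and its multiplier $\Gamma(1)$ is the multiplier $\Gamma(\chi)$ of $\Pi_\pi$. We must show that $\Gamma(\chi)J_\sigma(\overline v)\Gamma(\chi)^{-1}$ is independent of $\chi$, where $\overline v=\left(\begin{smallmatrix}1&0\\u&1\end{smallmatrix}\right)$.

For Schwartz functions $\Phi,\Psi$ on $\Mat_{r\times n}$, $w\in H$ and $\Re s$ large put
\begin{align*}
\Lambda_s(\Phi,w)(x)&=\int_{G_r}\Phi(h,hx)\nu(h)^{n/2+s}\sigma(h)^{-1}w\,dh,\\
\Lambda'_s(\Psi,w)(y)&=\int_{G_r}\Psi(h,hy)\nu(h)^{n/2+s}\sigma(h^t)w\,dh.
\end{align*}
If $\Phi(a,c)=\Phi_1(a)\Phi_2(c)$ and $\mathcal F$ denotes the Fourier transform on $\Mat_{r\times k}$, then
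\begin{align*}
\Lambda_s(\Phi,w)&=Z_{\Pi_\sigma}(\Phi_1,s)(\Phi_2\otimes w),\\
\Lambda'_s(\widehat\Phi,w)&=\mathcal F\int_{G_r}\widehat\Phi_1(h^t)\nu(h)^{r/2+s}\Pi_\sigma(h)(\Phi_2\otimes w)\,dh.
\end{align*}
By \eqref{eq:zeta} and the kernel theorem, both maps extend holomorphically to $\Re s>-\frac12$ as continuous $L^2$-valued maps on the whole Schwartz space. The image of $\Lambda_0$ spans a dense subspace, since $\Phi_1$ may be an approximate identity at $1_r$. By \eqref{eq:GJ} and continuity,
\begin{equation}\label{eq:twosections}
\Lambda'_0(\widehat\Phi,w)=\mathcal F\,\Gamma(\chi)\Lambda_0(\Phi,w).
\end{equation}

Now replace $\Phi(X)$ by $\Phi(X\overline v)$. For large $\Re s$ the function $\Lambda_s(\Phi,w)$ is then replaced by
$$|\det(1+xu)|^{-s}J_\sigma(\overline v)\Lambda_s(\Phi,w).$$
Away from the hypersurface $\det(1+xu)=0$ this identity continues to $s=0$. At the same time $\widehat\Phi(a,c)$ is replaced by $\widehat\Phi(a,c-au^t)$, so $\Lambda'_s(\widehat\Phi,w)$ is translated by $u^t$. By \eqref{eq:twosections} and density, $\mathcal F\Gamma(\chi)J_\sigma(\overline v)\Gamma(\chi)^{-1}\mathcal F^{-1}$ is this translation, which does not involve $\chi$.
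\end{proof}

\subsection{Analytic continuation}

Fix $\delta_1,\dots,\delta_q$ and a subspace $L\subset\R^q$ on which $\sum d_is_i=0$. Put
$$\mathcal T=\{s\in L+iL:|\Re s_i|<\tfrac12\text{ for all }i\},\qquad\pi_s=u(\delta_1,k)\nu^{s_1}\times\cdots\times u(\delta_q,k)\nu^{s_q}.$$
For $s\in iL$ this is a $k$-product. We call the family $\pi_s$ \emph{continuable} if for every $g$ the map $s\mapsto R_{\pi_s}(g)$ extends from $iL$ to a holomorphic map $s\mapsto R_s(g)$ on $\mathcal T$, with $\sup_g\|R_s(g)\|$ locally bounded in $s$.

\begin{proposition}\label{prop:continuation}
\begin{enumerate}
\item If the family is continuable, then for all $s\in\mathcal T$ the representation $\pi_s$ is irreducible, and $R_s$ is a uniformly bounded realization of it which extends $\cK_m$.
\item If $S_{\pi_s}=S$ is independent of $s\in iL$, then the family is continuable and
$$R_s(\overline v)=\Gamma_s^{-1}S(\overline v)\Gamma_s,\qquad\Gamma_s=\prod_i\Gamma(\delta_i\nu^{s_i}).$$
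\item If $\pi_s\times\one$ is continuable, then so is $\pi_s$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A holomorphic function on $\mathcal T$ is determined by its values on $iL$. Hence $R_s$ is a homomorphism extending $\cK_m$, and in particular it is irreducible. By Vitali's theorem it is weakly continuous in $g$, hence strongly continuous. The $K$-isotypic projections of $R_s$ are holomorphic families of idempotents, so their ranks are constant and finite. Thus $R_s$ is admissible. For bi-$K$-finite $f\in C_c^\infty(G_n)$, the functions $\tr R_s(f)$ and $\tr\pi_s(f)$ are holomorphic and agree on $iL$. So $\pi_s$ has the character of the irreducible representation $R_s$.

(2) By Lemma~\ref{lem:gamma}, the operators $\Gamma_s^{\pm1}$ are holomorphic and locally bounded on $\mathcal T$. Each $g\in G_n$ is a product of a bounded number of elements of $P\cup\overline V$. This follows from Gaussian elimination, since the elementary matrices in the lower right block are commutators of elements of $V$ and $\overline V$. Applying $\cK_m$ and $\Gamma_s^{-1}S\Gamma_s$ to such a word gives the required extension.

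(3) Let $Q\subset G_{n+k}$ be the stabilizer of the subspace $Y$ spanned by the first $n-k$ and the last $k$ basis vectors. The orbit of $P_{n+k}$ through the base point $x_0$ of $Q\backslash G_{n+k}$ is open and dense. Choose a Borel section $x\mapsto p_x\in P_{n+k}$ of this orbit, continuous near $x_0$, with $p_{x_0}=1$. For $s\in iL$ we can realize $\pi_s\times\one$ on $L^2(Q\backslash G_{n+k};\cK_m)$ by
$$(g\phi)(x)=j(x,g)^{1/2}R_{\pi_s}(c(x,g))\phi(xg).$$
Here $j$ is the Jacobian and $c(x,g)$ is the action of $p_xgp_{xg}^{-1}\in Q$ on $Y$. For $g\in P_{n+k}$ we have $c(x,g)\in P_n$, so the action of $P_{n+k}$ is independent of $s$. One fixed unitary operator therefore identifies all these realizations with $R_{\pi_s\times\one}$. It follows that multiplication by $R_{\pi_s}(c(x,g))$ extends holomorphically to $\mathcal T$, with bounds uniform in $g$.

Given $h\in G_n$, choose $g\in Q$ acting on $Y$ by $h$. Then $c(x,g)\to h$ as $x\to x_0$. Compress the multiplication operator to $\phi_\epsilon\otimes\cK_m$, where the $\phi_\epsilon$ are normalized indicator functions of neighborhoods shrinking to $x_0$. We obtain a locally bounded sequence of holomorphic operator-valued functions on $\mathcal T$ which converges weakly to $R_{\pi_s}(h)$ for $s\in iL$. By Vitali's theorem it converges weakly on all of $\mathcal T$, and the limit satisfies the same bounds.
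\end{proof}

These two propositions already settle the case $F=\C$.

\subsection{Speh factors over the real numbers}

Let $F=\R$. We use Mili\v ci\'c's theorem \cite{Milicic}: if the characters of a sequence of irreducible unitary representations converge to the character of a representation of finite length, then every composition factor of the latter is a limit of the sequence in the unitary dual.

\begin{lemma}\label{lem:ends}
Let $t\in i\R$, and let $(u,B)$ be $(\one\nu^t,\ u_1\nu^t)$ or $(u_l\nu^t,\ u_{l+1}\nu^t\times u_{l-1}\nu^t)$ with $l\geq1$. Let $\pi$ be a possibly empty $k$-product. If $S_{\pi\times u\nu^s\times u\nu^{-s}}=S$ for all $s\in i\R$, then $S_{\pi\times B}=S$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:continuation} gives realizations $R_s$ of $\pi\times u\nu^s\times u\nu^{-s}$ for $0\leq s<\frac12$. By Lemma~\ref{lem:gamma} the operators $\Gamma_s$, and hence the $R_s$, are unitary.

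As $s\to\frac12$, formula \eqref{eq:gammaends} shows that the function defining $\Gamma_s$ tends to the one defining $\Gamma(\pi\times B)$. The exceptional $\rho$ form a set which meets each orbit $\{\rho\nu^{iy}:y\in\R\}$ in finitely many points. This set is null by Fubini's theorem, because $\cK_m\nu^{iy}\simeq\cK_m$ makes the spectral measure quasi-invariant under twisting. Hence, strongly,
\begin{equation}\label{eq:limit}
R_s(\overline v)\longrightarrow\Gamma(\pi\times B)^{-1}S(\overline v)\Gamma(\pi\times B).
\end{equation}

By Proposition~\ref{prop:Speh} and Mili\v ci\'c's theorem, $\pi\times B$ is a limit of the $R_s$. Given a unit vector $\eta\in\cK_m$, there are thus $s_j\to\frac12$ and unit vectors $\eta_j$ with
$$(R_{s_j}(g)\eta_j,\eta_j)\longrightarrow(R_{\pi\times B}(g)\eta,\eta)$$
locally uniformly in $g$. On $P$ all these representations equal $\cK_m$. The real algebraic group $P$ is of type I, so the image of $C^*(P)$ under $\cK_m$ contains the projection onto $\C\eta$. Therefore $|(\eta_j,\eta)|\to1$, and we may replace $\eta_j$ by $\eta$. Since $\eta$ was arbitrary, the limit in \eqref{eq:limit} is $R_{\pi\times B}(\overline v)$.
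\end{proof}

\begin{proposition}\label{prop:padding}
For each $l\geq0$ there is an integer $j_l$ such that
$$S_{\pi\times u_l\nu^t\times\one^j}=S_{\pi\times\one^{j+2}}$$
for all $j\geq j_l$, all $t\in i\R$ and all possibly empty $k$-products $\pi$.
\end{proposition}

\begin{proof}
For $l=0$ this is Proposition~\ref{prop:character}. For $l=1$ it follows from that proposition and Lemma~\ref{lem:ends}. Suppose that it holds for $l$ and $l-1$, and let $j\geq\max(j_l,j_{l-1})$. Using the statement for $l$ twice gives
$$S_{\pi\times u_l\nu^{t+s}\times u_l\nu^{t-s}\times\one^j}=S_{\pi\times\one^{j+4}}\qquad(s\in i\R).$$
Lemma~\ref{lem:ends} and the statement for $l-1$ then give
$$S_{\pi\times\one^{j+4}}=S_{\pi\times u_{l+1}\nu^t\times u_{l-1}\nu^t\times\one^j}=S_{\pi\times u_{l+1}\nu^t\times\one^{j+2}}.\qedhere$$
\end{proof}

\subsection{The sufficient conditions}

Let $F$ again be $\R$ or $\C$.

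\begin{theorem}\label{thm:sufficient}
Every product \eqref{eq:product} satisfying \eqref{eq:conditions} is irreducible and uniformly boundable. If all $k_i$ equal $k$, it has a uniformly bounded realization extending $\cK_m$. If moreover all $\delta_i$ are characters and $m\geq2$, then $\overline v\in\overline V$ acts by $\Gamma_s^{-1}S_{\one^m}(\overline v)\Gamma_s$.
\end{theorem}

\begin{proof}
Suppose first that all $k_i$ equal $k$. The case $m=1$ is trivial. Let $L$ be the hyperplane $\sum d_is_i=0$.

If all $\delta_i$ are characters, apply Proposition~\ref{prop:character} to one factor at a time. This gives $S_{\pi_s}=S_{\one^m}$ for $s\in iL$, and parts (2) and (1) of Proposition~\ref{prop:continuation} give the claim.

For general $\delta_i$, Propositions~\ref{prop:character} and~\ref{prop:padding} give an integer $j$ with $S_{\pi_s\times\one^j}=S_{\one^{m+j}}$ for all $s\in iL$. By Proposition~\ref{prop:continuation}~(2) the family $\pi_s\times\one^j$ is continuable. By part (3), used $j$ times, so is $\pi_s$, and part (1) applies.

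Finally, group the factors of an arbitrary product according to the value of $k_i$. Each group is irreducible and uniformly boundable, and so is their product by Theorem~\ref{thm:structure}~(2).
\end{proof}

Theorems~\ref{thm:necessary} and~\ref{thm:sufficient} together prove Theorem~\ref{thm:A}.

\section{Applications}

We apply the classification first to the principal series and to $\SL(n,F)$, and then to the decay of matrix coefficients.

\subsection{Principal series and special linear groups}

\begin{corollary}\label{cor:principal}
\begin{enumerate}
\item Let $\chi_i$ be unitary characters of $F^\times$ and $s_i\in\R$. The representation $\chi_1\nu^{s_1}\times\cdots\times\chi_n\nu^{s_n}$ is irreducible and uniformly boundable if and only if $\sum_is_i=0$ and $\max_i|s_i|<\frac12$.
\item An irreducible admissible representation of $\SL(n,F)$ has a uniformly bounded realization if and only if it occurs in the restriction of one of the representations in Theorem~\ref{thm:A}.
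\end{enumerate}
\end{corollary}

\begin{proof}
The characters of $G_1$ are among the primes of Theorem~\ref{thm:VT}, so (1) follows from Theorem~\ref{thm:A} and unique factorization. For (2), extend the representation to $F^\times\cdot\SL(n,F)$ by a unitary central character. This subgroup has index at most two in $G_n$. Induction, restriction and passage to subquotients preserve uniform boundedness, which gives both implications.
\end{proof}

\begin{example}
Let $n\geq3$, and let $\pi$ be the product of the character $\nu^s$ of $G_{n-1}$ and the character $\nu^{-(n-1)s}$ of $G_1$, where $0<s<\frac1{2(n-1)}$. This is a degenerate principal series on projective space. It has trivial central character, and $\pi\times\pi^+$ is irreducible and unitarizable. Nevertheless $\pi$ is not uniformly boundable, however small $s$ is, because the relations in \eqref{eq:conditions} fail for $k=1$ and $k=n-1$.
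\end{example}

\subsection{Decay of matrix coefficients}

Say that a representation of $G_n$ is \emph{almost $L^p$} if its $K$-finite matrix coefficients lie in $L^{p+\epsilon}(\SL(n,F))$ for all $\epsilon>0$. For $n\geq3$ every infinite-dimensional irreducible unitary representation is almost $L^{2(n-1)}$ (see \cite{Oh}).

\begin{corollary}\label{cor:decay}
For $n\geq3$, every infinite-dimensional irreducible $\pi\in\cU_n$ is almost $L^{2(n-1)}$.
\end{corollary}

\begin{proof}
Write $\pi$ as in \eqref{eq:product}. The real part $\lambda\in\R^n$ of its Langlands parameter consists of the numbers $s_i+\frac{k_i+1}2-a$, $1\leq a\leq k_i$, each repeated $d_i$ times. For $p\geq2$, an irreducible representation with unitary central character is almost $L^p$ if and only if, for every $j$, the sum of the $j$ largest entries of $\lambda$ is at most $(1-\frac2p)\frac{j(n-j)}2$ (see \cite[Chapter~VIII]{Knapp}). This is a convex condition on $\lambda$.

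Replacing each factor with $d_i=2$ by two characters of $G_{k_i}$ with exponent $s_i$ does not change $\lambda$. So we may assume that all $d_i=1$, that all $\delta_i$ are trivial, and that there are at least two factors. Put $c=\max|s_i|$. For each $k$, the exponents with $k_i=k$ lie in the polytope defined by $|s_i|\leq c$ and $\sum s_i=0$. A vertex of this polytope has equally many entries $c$ and $-c$, and its other entries vanish. Hence $\lambda$ is a convex combination of the vectors attached to infinite-dimensional unitary products from Theorem~\ref{thm:VT}, and each of these satisfies the condition.
\end{proof}

\end{document}
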